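\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\HM}{\operatorname{HM}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{spt}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exmp}[equation]{Example}
\numberwithin{equation}{section}

\title[Multilinear Schur multipliers]{A multilinear H\"ormander--Mikhlin theorem for Schur multipliers}
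\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a multilinear H\"ormander--Mikhlin theorem for Schur multipliers on non-commutative $L^p$ spaces. The symbols need not have Toeplitz form, and the required regularity, more than $d/2$ derivatives in each $\R^d$ variable, is optimal. The theorem is a case of a criterion that only asks for a local factorization of the symbol into H\"older continuous functions. The same criterion settles the several-variable form of Koplienko's problem: along a segment of commuting self-adjoint tuples, spectral shift measures of order $n$ exist for perturbations in the Schatten class $S^n$. We also obtain a local Coifman--Meyer theorem on every unimodular Lie group. The proof represents the multiplier by dyadic model operators and applies to them the induction on the linearity of Di Plinio, Li, Martikainen and Vuorinen.
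\end{abstract}

\maketitle

\section{Introduction}
A Schur multiplier multiplies the entries $a_{xy}$ of a matrix by a fixed symbol $M(x,y)$. The symbols that act boundedly in the operator norm are described by Grothendieck's factorization theorem. On the Schatten classes $S^p$, $1<p<\infty$, there are many more, and they are found through sufficient conditions. For Toeplitz symbols $M(x,y)=m(x-y)$ on $\R^d$ such conditions come from vector-valued harmonic analysis, because $S^p$ is a UMD space. This route led Potapov and Sukochev \cite{PS} to the solution of Krein's problem on operator Lipschitz functions. Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT} later showed that the Toeplitz structure can be dropped: a H\"ormander--Mikhlin condition away from the diagonal is enough. A second proof is in \cite{GPPR}.

This article is about the \emph{multilinear} theory. Let $\calN$ be a von Neumann algebra with a normal, semifinite, faithful trace $\tau$. Let $(e_x)_{x\in\Omega}$ be projections in $\calN$ with sum $1$, indexed by a finite set $\Omega\subset\R^d$. A symbol $M\colon(\R^d)^{n+1}\to\C$ defines the $n$-linear Schur multiplier, or multiple operator integral,
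\begin{equation}\label{eq:TM}
T_M(a_1,\dots,a_n)=\sum_{x\in\Omega^{n+1}}M(x_0,\dots,x_n)\,e_{x_0}a_1e_{x_1}\cdots a_ne_{x_n}.
\end{equation}
Given exponents
\begin{equation}\label{eq:exp}
1<p_1,\dots,p_n,p<\infty,\qquad \frac1p=\sum_{j=1}^n\frac1{p_j},
\end{equation}
we let $\|M\|_{\vec p}$ be the supremum, over all $\calN$, $\tau$ and $(e_x)$, of the norm of $T_M\colon\prod_jL^{p_j}(\calN)\to L^p(\calN)$. Bounds for this quantity pass to continuous spectral measures, see Lemma \ref{lem:limit}.

These operators arise as higher derivatives of operator functions, and by transference from multilinear Fourier multipliers on groups \cite{CKV}. The known estimates for singular symbols rely on special structure. Potapov, Skripka and Sukochev \cite{PSS} bounded the divided differences of a function of one variable and thereby proved the conjecture of Koplienko \cite{Kop} on higher order spectral shift. Toeplitz symbols can be reached by transference from the theorem of Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV} on multilinear singular integrals. Caspers and Reimann \cite{CR} combined the bilinear Toeplitz case with \cite{CGPT} by means of identities for second order divided differences, and bilinear examples on the Heisenberg group were constructed in \cite{CJKM}. To our knowledge, it has remained open whether the theorem of \cite{CGPT} has a multilinear counterpart.

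A related problem concerns functions of several commuting operators. The first order $S^p$ estimates are due to Kissin, Potapov, Shulman and Sukochev \cite{KPSS}. Trace formulas of order one and two were found by Skripka \cite{Sk}. Chattopadhyay, Giri and Pradhan \cite{CGP} reached every order $n$, for analytic functions and Hilbert--Schmidt perturbations. The natural class of perturbations is $S^n$, and already in one variable the step from $S^2$ to $S^n$ is the main difficulty in Koplienko's conjecture. As far as we know, this step has not been taken in several variables.

We solve both problems, the second one for self-adjoint tuples.

\subsection{Main results}
For $x\in(\R^d)^{n+1}$ put $\delta(x)=\max_{i,j}|x_i-x_j|$, so that $\{\delta=0\}$ is the diagonal. Let $H^s_\otimes$ be the product Sobolev space on $(\R^d)^n$, with norm $\|\prod_j(1+|\eta_j|)^s\,\widehat G(\eta)\|_{L^2}$. Fix $\Psi\in C_c^\infty(\R^{nd}\setminus\{0\})$ without zeros in $\{1\le|\xi|\le2\}$. For $0\le m\le n$, $y\in\R^d$ and $r>0$, let $M_{m,y,r}$ be the function of $(\xi_j)_{j\neq m}$ obtained from $M$ by setting $x_m=y$ and $x_j=y+r\xi_j$ for $j\ne m$. Define
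\[
\|M\|_{\HM_s}=\sup_x|M(x)|+\sup_{m,y,r}\|\Psi M_{m,y,r}\|_{H^s_\otimes}.
\]

\begin{thm}\label{thm:HM}
Let $n,d\ge1$ and $s>d/2$, and let the exponents satisfy \eqref{eq:exp}. If $M$ is continuous off the diagonal, then
\[
\|M\|_{\vec p}\lesssim\|M\|_{\HM_s}.
\]
In particular, $\|M\|_{\vec p}\lesssim1$ whenever $|M|\le1$ and, off the diagonal,
\begin{equation}\label{eq:mikhlin}
|\partial^\beta M(x)|\le\delta(x)^{-|\beta|},\qquad|\beta|\le\lfloor nd/2\rfloor+1.
\end{equation}
\end{thm}

For $n=1$ this is the boundedness statement of \cite{CGPT}; we do not recover the optimal dependence on $p$ obtained there. For $n\ge2$ the hypothesis is modelled on the scalar multiplier theorems of Tomita \cite{To} and Grafakos, Miyachi and Tomita \cite{GMT}. The theorem fails for $s\le d/2$, except in the trivial case $n=1$, $p=2$; see Section \ref{sec:sharp}.

Our first application is to Fourier multipliers. Let $G$ be a unimodular Lie group of dimension $d$ with left regular representation $\lambda$, and let $L^p(\widehat G)$ be the $L^p$ space of its von Neumann algebra with the Plancherel trace. The following is a multilinear form of the local multiplier theorem that Parcet, Ricard and de la Salle \cite{PRS} proved for special linear groups.

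\begin{cor}\label{cor:Lie}
There is a neighbourhood $U$ of the identity in $G$ with the following property. Let $m$ be supported in $U\times\dots\times U\subset G^n$ and satisfy
\[
|\partial_\xi^\beta\, m(\exp\xi_1,\dots,\exp\xi_n)|\le|\xi|^{-|\beta|},\qquad\xi\ne0,\quad|\beta|\le\lfloor nd/2\rfloor+1,
\]
in the exponential chart. Then for exponents as in \eqref{eq:exp} and $f_j\in C_c^\infty(G)$,
\[
\Big\|\int_{G^n}m(g)\prod_{j=1}^nf_j(g_j)\,\lambda(g_1\cdots g_n)\ud g\Big\|_{L^p(\widehat G)}\lesssim\prod_{j=1}^n\|\lambda(f_j)\|_{L^{p_j}(\widehat G)}.
\]
\end{cor}

We turn to operator functions. A \emph{commuting tuple} is a $d$-tuple of commuting self-adjoint elements of $\calN$. A norm of a tuple is the maximum of the norms of its entries.

\begin{thm}\label{thm:tuples}
Let $n\ge1$ and $1<p<\infty$, and let $t\mapsto A(t)$ be a path of commuting tuples of class $C^n$ in the operator norm. If $A^{(j)}(t)\in L^{np/j}(\calN)$ for $1\le j\le n$, then every Schwartz function $f$ on $\R^d$ satisfies
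\[
\Big\|\frac{\mathrm d^n}{\mathrm dt^n}f(A(t))\Big\|_p\le C_{n,d,p}\sum_{m=1}^n\|\nabla^mf\|_\infty\sum_{\substack{n_1+\dots+n_m=n\\ n_j\ge1}}\ \prod_{j=1}^m\|A^{(n_j)}(t)\|_{np/n_j}.
\]
If $t\mapsto A(t)-A(0)$ is also of class $C^n$ in $L^p(\calN)$, then so is $t\mapsto f(A(t))-f(A(0))$ for every $f\in C^n(\R^d)$.
\end{thm}

\begin{cor}[Koplienko's problem in several variables]\label{cor:kop}
Let $n\ge2$. Suppose that $A+tV$ is a commuting tuple for $0\le t\le1$ and that $V\in L^n(\calN)$. Then there are complex measures $\mu_\beta$ on $\R^d$, $|\beta|=n$, with $\|\mu_\beta\|\le C_{n,d}\|V\|_n^n$, such that for all Schwartz functions $f$
\[
\tau\Big(f(A+V)-\sum_{k=0}^{n-1}\frac1{k!}\frac{\mathrm d^k}{\mathrm dt^k}\Big|_{t=0}f(A+tV)\Big)=\sum_{|\beta|=n}\int_{\R^d}\partial^\beta f\ud\mu_\beta.
\]
\end{cor}

Commutativity along the segment is what gives $f(A+tV)$ its meaning. The papers \cite{Sk,CGP} also treat tuples of contractions, which we do not consider. For $d=1$ the corollary is in \cite{PSS}, where the measure is moreover shown to be absolutely continuous; for differentiability in one variable see \cite{LMS,CCGP}.

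Theorem \ref{thm:tuples} is not deduced from Theorem \ref{thm:HM}, since a bound on $\nabla^mf$ gives the relevant symbols too little Sobolev regularity when $d$ is large. Both results come from a more general criterion, Theorem \ref{thm:main}.

\subsection{Proof techniques and novelties}
A dyadic grid on the index space $\R^d$ determines a filtration of $\calN$ by block diagonal algebras $\calN_k$, with conditional expectations $E_k$. We show that the multilinear form of $T_M$ is an average of model forms
\[
\sum_k\tau(\theta_{k,0}\,E_ka_1\,\theta_{k,1}\,E_ka_2\cdots\theta_{k,n}\,E_ka_{n+1}),
\]
in which the $\theta_{k,j}$ are central contractions of $\calN_{k-l}$ with product zero. The weight of such a form decays geometrically in the complexity $l$. This plays the role that Hyt\"onen's representation theorem \cite{Hy} has for singular integrals.

The model forms contain several non-cancellative factors. We remove them by the method of \cite{DLMV}. Stein's inequality takes the expectation off the last factor of a product, and H\"older's inequality splits that factor away. What remains is a shorter product in another $L^q$ space, where Stein's inequality applies again. Lemma \ref{lem:induction} is this argument, transplanted to non-commutative filtrations. The lack of Toeplitz structure is carried by the coefficients $\theta_{k,j}$. Being central, they can be absorbed into martingale differences by the Burkholder inequality of Junge and Xu \cite{JX}. The resulting loss is linear in $l$, which is why any amount of H\"older continuity suffices.

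Sobolev symbols are factorized by random Fourier series, in the spirit of Blei's multilinear Grothendieck inequalities \cite{Bl}. For Theorem \ref{thm:tuples} we encode a commuting tuple in a single operator using Clifford matrices, an idea of McIntosh and Pryde \cite{MP}. This gives symbols that decay away from the diagonal, and a Richardson extrapolation corrects their values on it.

\section{Definitions and preliminaries}
\subsection{Basic notation}
Constants implied by $\lesssim$ and $\sim$ may depend on $n$, $d$, the exponents, the smoothness parameters and fixed cutoff functions. They never depend on $\calN$ or on the projections. We write $\|\cdot\|_p$ for the norm of $L^p=L^p(\calN)$. Under \eqref{eq:exp} we set $p_{n+1}=p'$, so that $\sum_{j=1}^{n+1}1/p_j=1$.

\subsection{Dyadic notation}\label{sec:dyadic}
A dyadic grid $\calD=\bigcup_k\calD_k$ consists of nested partitions $\calD_k$ of $\R^d$ into half-open cubes of side length $\ell(Q)=2^k$. We use the standard fact that there are $3^d$ grids such that every ball $B$ lies in a cube $Q$ from one of them with $\ell(Q)\lesssim\operatorname{diam}B$.

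\subsection{Non-commutative martingales}
Suppose $\tau(1)=1$. Let $(\calN_k)$ be a finite increasing sequence of unital von Neumann subalgebras, with trace preserving conditional expectations $E_k$, and let $\Delta_k=E_k-E_{k-1}$. With independent random signs $\varepsilon_k$, put
\[
\|(y_k)\|_{\Rad_q}=\Big(\E\Big\|\sum_k\varepsilon_ky_k\Big\|_q^2\Big)^{1/2}.
\]
The Burkholder--Gundy and Stein inequalities of Pisier and Xu \cite{PX}, together with the non-commutative Khintchine inequality \cite{LPP}, give
\begin{equation}\label{eq:stein}
\|(\Delta_ka)\|_{\Rad_q}\lesssim\|a\|_q,\qquad\|(E_ky_k)\|_{\Rad_q}\lesssim\|(y_k)\|_{\Rad_q},\qquad1<q<\infty.
\end{equation}
The Burkholder inequality of \cite{JX} states that for martingale differences $y_k=\Delta_ky_k$ and $2\le q<\infty$,
\begin{equation}\label{eq:burk}
\Big\|\sum_ky_k\Big\|_q\sim\Big(\sum_k\|y_k\|_q^q\Big)^{\frac1q}+\Big\|\sum_kE_{k-1}(y_k^*y_k)\Big\|_{q/2}^{\frac12}+\Big\|\sum_kE_{k-1}(y_ky_k^*)\Big\|_{q/2}^{\frac12}.
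\end{equation}

\subsection{Multiple operator integrals and model operators}
Consider a symbol of the form
\begin{equation}\label{eq:fact}
M(x)=\int\prod_{j=0}^n\theta_j(x_j,\omega)\ud\mu(\omega),
\end{equation}
where $\mu$ is a finite positive measure and the $\theta_j$ are uniformly bounded, measurable in $\omega$ and continuous in $x_j$. For a commuting tuple $A$ we set
\[
T^A_M(a_1,\dots,a_n)=\int\theta_0(A,\omega)a_1\theta_1(A,\omega)\cdots a_n\theta_n(A,\omega)\ud\mu(\omega).
\]

\begin{lem}\label{lem:limit}
\textup{(a)} The operator $T_M^A$ does not depend on the representation \eqref{eq:fact}, and its norm from $\prod_jL^{p_j}$ to $L^p$ is at most $\|M\|_{\vec p}$.

\textup{(b)} Let $M$ be any bounded symbol that is continuous off the diagonal, and let $\rho$ be a $\sigma$-finite Borel measure on $\R^d$ without atoms. If $a_j\in S^2\cap S^{p_j}$ act on $L^2(\rho)$, then the operator with kernel
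\[
(x_0,x_n)\mapsto\int M(x)\prod_{j=1}^na_j(x_{j-1},x_j)\ud\rho(x_1)\cdots\mathrm d\rho(x_{n-1})
\]
has $S^p$ norm at most $\|M\|_{\vec p}\prod_j\|a_j\|_{p_j}$.
\end{lem}
\begin{proof}
Let $q_\nu\colon\R^d\to\R^d$ be Borel maps with finite range that tend to the identity locally uniformly. In (a), let $e_x$ be the spectral projection of $A$ for the set $q_\nu^{-1}(x)$. Then \eqref{eq:TM} equals $T_M^{q_\nu(A)}(a_1,\dots,a_n)$, which tends to $T_M^A(a_1,\dots,a_n)$ in $L^p$ by dominated convergence. In (b), let $e_x$ be multiplication by the indicator of $q_\nu^{-1}(x)$. The diagonal is a null set, so \eqref{eq:TM} tends in $S^2$ to the stated operator. The $S^p$ norm is lower semicontinuous under this convergence.
\end{proof}

A \emph{Schur shift} of complexity $l\ge1$ on a grid $\calD$ is a symbol
\begin{equation}\label{eq:shift}
S(x)=\sum_{Q\in\calD}\prod_{j=0}^n\theta_{Q,j}(x_j),
\end{equation}
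where the sum is finite and the following conditions hold:
\begin{itemize}
\item $|\theta_{Q,j}|\le1_Q$;
\item $\theta_{Q,j}$ is constant on each cube of $\calD$ of side length $2^{-l}\ell(Q)$;
\item $\theta_{Q,0}(y)\theta_{Q,1}(y)\cdots\theta_{Q,n}(y)=0$ for every $y\in\R^d$.
\end{itemize}

\section{Locally factorizable symbols and their boundedness}
\subsection{Locally factorizable symbols}
The \emph{Whitney box} centred at a point $c\in(\R^d)^{n+1}$ with $\delta(c)>0$ is
\[
W_c=\prod_{j=0}^nB(c_j,\delta(c)/4).
\]
Two of these $n+1$ balls are at distance $\delta(c)/2$ from each other.

\begin{defn}
Let $0<\alpha\le1$. We denote by $[M]_{c,\alpha}$ the infimum of the total mass of $\mu$ over all representations \eqref{eq:fact}, valid for $x\in W_c$, in which
\[
|\theta_j(y,\omega)|\le1,\qquad|\theta_j(y,\omega)-\theta_j(y',\omega)|\le\Big(\frac{|y-y'|}{\delta(c)}\Big)^\alpha
\]
for $y,y'\in B(c_j,\delta(c)/4)$. We call $M$ \emph{locally factorizable} if
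\[
[M]_\alpha=\sup_{y\in\R^d}|M(y,\dots,y)|+\sup_c[M]_{c,\alpha}<\infty.
\]
\end{defn}

The quantity $[\,\cdot\,]_{c,\alpha}$ is a seminorm. Factors that are not normalized may be used as well, if their norms are moved into $\mu$.

\begin{exmp}\label{ex:smooth}
Let $\eta$ be supported in $\prod_jB(c_j,\delta(c)/3)$, with $|\partial^\beta\eta|\lesssim_\beta\delta(c)^{-|\beta|}$. Fourier inversion writes $\eta$ as an integral of the products $\prod_je^{i\xi_j\cdot x_j}$, and
\[
\int|\widehat\eta(\xi)|(1+\delta(c)|\xi|)^{n+1}\ud\xi\lesssim1.
\]
Hence $[\eta]_{c,\alpha}\lesssim1$. Using a cutoff, the same follows for any symbol that obeys these derivative bounds on $\prod_jB(c_j,\delta(c)/3)$.
\end{exmp}

\subsection{Symbols with Sobolev regularity}
\begin{prop}\label{prop:sob}
If $s>d/2$, there is $\alpha>0$ such that $[M]_\alpha\lesssim\|M\|_{\HM_s}$ for all $M$ that are continuous off the diagonal.
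\end{prop}
\begin{proof}
Let $\|M\|_{\HM_s}=1$. By dilation it suffices to estimate $[M]_{c,\alpha}$ when $\delta(c)=1$. Take $\chi\in C_c^\infty(B(0,1/3))$ equal to $1$ on $B(0,1/4)$, and put $\widetilde M(x)=M(x)\prod_j\chi(x_j-c_j)$. On the support of $\widetilde M$ we have $1/3\le\delta\le5/3$. Translations, multiplication by test functions and dilations by factors comparable to $1$ are bounded on $H^s_\otimes$. A finite partition of unity therefore shows that, when any one variable is frozen, $\widetilde M$ has $H^s_\otimes$ norm $\lesssim1$ in the others.

Regard $\widetilde M$ as a function on $(\R^d/\Z^d)^{n+1}$. Because of its support, the periodic Sobolev norms obey the same bounds. By the Cauchy--Schwarz inequality for Fourier series, $\widetilde M$ is H\"older continuous of some order $b=b(s,d)>0$ in the variables that are not frozen. Freezing $x_1$, we get this for $x_0$. Now write
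\[
\widetilde M(x)=\sum_{u\in(\Z^d)^n}C_u(x_0)\prod_{j=1}^ne^{2\pi iu_j\cdot x_j},\qquad\langle u\rangle=\prod_{j=1}^n(1+|u_j|).
\]
We have $\sum_u\langle u\rangle^{2s}|C_u(y)|^2\lesssim1$ and $\sum_u|C_u(y)-C_u(y')|^2\lesssim|y-y'|^{2b}$. Fix $\sigma\in(d/2,s)$. H\"older's inequality gives
\begin{equation}\label{eq:interp}
\sum_u\langle u\rangle^{2\sigma}|C_u(y)-C_u(y')|^2\lesssim|y-y'|^{2b(1-\sigma/s)}.
\end{equation}
With independent random signs $\varepsilon^j_v$, $1\le j\le n$, $v\in\Z^d$, define
\[
\theta_0(y)=\sum_u\varepsilon^1_{u_1}\cdots\varepsilon^n_{u_n}\langle u\rangle^\sigma C_u(y),\qquad\theta_j(y)=\sum_{v\in\Z^d}\varepsilon^j_v\frac{e^{2\pi iv\cdot y}}{(1+|v|)^\sigma}.
\]
By the iterated Khintchine inequality these series converge in every moment, and $\widetilde M(x)=\E\prod_{j=0}^n\theta_j(x_j)$. The same inequality, with \eqref{eq:interp} and $\sigma>d/2$, gives an $\alpha>0$ such that
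\[
\E|\theta_j(y)|^q\lesssim_q1,\qquad\E|\theta_j(y)-\theta_j(y')|^q\lesssim_q|y-y'|^{2\alpha q}
\]
for all $q<\infty$ and $0\le j\le n$. Kolmogorov's continuity theorem provides versions of the $\theta_j$ with $\E\|\theta_j\|_{C^\alpha}^{n+1}\lesssim1$. Thus $[M]_{c,\alpha}\le\E\prod_j\|\theta_j\|_{C^\alpha}\lesssim1$.
\end{proof}

\subsection{Proof of the main theorem}
We now prove the general criterion. The only fact borrowed from later is Theorem \ref{thm:shift}, which says that a Schur shift of complexity $l$ satisfies $\|S\|_{\vec p}\lesssim l$.

\begin{thm}\label{thm:main}
For $0<\alpha\le1$ and exponents as in \eqref{eq:exp}, we have $\|M\|_{\vec p}\lesssim[M]_\alpha$.
\end{thm}
\begin{proof}
Let $[M]_\alpha=1$ and fix $(e_x)_{x\in\Omega}$. The diagonal contributes to \eqref{eq:TM} the product of the contraction $\sum_yM(y,\dots,y)e_y$ and the elements $\sum_ye_ya_je_y$. This is bounded by H\"older's inequality, so we may assume that $M$ vanishes on the diagonal.

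Take a smooth Whitney partition of unity $(\eta_i)$ of $\{\delta>0\}$. Here $\eta_i$ is supported in $\prod_jB(c^i_j,\delta_i/8)$, where $\delta_i=\delta(c^i)$, it satisfies $|\partial^\beta\eta_i|\lesssim_\beta\delta_i^{-|\beta|}$, and the boxes $W_{c^i}$ have bounded overlap. Only finitely many $\eta_i$ meet $\Omega^{n+1}$, and we discard the others. Expand $\eta_i$ as in Example \ref{ex:smooth}. Attach to its $j$th factor a smooth cutoff that equals $1$ on $B(c_j^i,\delta_i/8)$ and vanishes outside $B(c^i_j,\delta_i/5)$, and multiply by a factorization of $M$ on $W_{c^i}$. We obtain a representation \eqref{eq:fact} of $\eta_iM$ on the whole space, with a probability measure $\mu_i$. The $j$th factor is supported in $B(c^i_j,\delta_i/4)$, and it is bounded and $\alpha$-H\"older at scale $\delta_i$ with constants $\lesssim1$.

For each $i$ choose a cube $Q_i\supset B(c_0^i,2\delta_i)$ with $\ell(Q_i)\sim\delta_i$ from one of the grids of Section \ref{sec:dyadic}. By bounded overlap and a comparison of volumes, each cube is chosen boundedly many times. So the indices fall into boundedly many families, in each of which the grid is fixed and $i\mapsto Q_i$ is injective. Consider one family and integrate last with respect to the product of the $\mu_i$. It remains to bound a finite sum
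\[
S(x)=\sum_{Q\in\calD}\prod_{j=0}^n\theta_{Q,j}(x_j)
\]
in which $|\theta_{Q,j}|\le1_Q$ and $|\theta_{Q,j}(y)-\theta_{Q,j}(y')|\le(|y-y'|/\ell(Q))^\alpha$. Moreover, for each $Q$, two of the $\theta_{Q,j}$ have supports at distance $\gtrsim\ell(Q)$.

On each cube of $\calD$ of side length $2^{-l}\ell(Q)$, let $\theta^l_{Q,j}$ equal the value of $\theta_{Q,j}$ at the centre of that cube. Then $\theta^l_{Q,j}\to\theta_{Q,j}$ uniformly and $|\theta^l_{Q,j}-\theta^{l-1}_{Q,j}|\lesssim2^{-\alpha l}1_Q$. There is $1\le l_0\lesssim1$ such that any approximations of levels at least $l_0$ of the two separated functions still have disjoint supports. By telescoping,
\begin{align*}
S(x)={}&\sum_Q\prod_j\theta^{l_0}_{Q,j}(x_j)\\
&+\sum_{l>l_0}\sum_{m=0}^n\sum_Q(\theta^l_{Q,m}-\theta^{l-1}_{Q,m})(x_m)\prod_{j<m}\theta^l_{Q,j}(x_j)\prod_{j>m}\theta^{l-1}_{Q,j}(x_j).
\end{align*}
The first sum is a Schur shift of complexity $l_0$. For fixed $l$ and $m$, the last sum over $Q$ is $C2^{-\alpha l}$ times a Schur shift of complexity $l$. Theorem \ref{thm:shift} gives $\|S\|_{\vec p}\lesssim l_0+\sum_ll2^{-\alpha l}\lesssim1$.
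\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HM}]
Combine Proposition \ref{prop:sob} and Theorem \ref{thm:main}. Under \eqref{eq:mikhlin}, take $s=(\lfloor nd/2\rfloor+1)/n$ and use $\prod_j(1+|\eta_j|)^s\le(1+|\eta|)^{ns}$.
\end{proof}

\section{Boundedness of multilinear Schur shifts}
We begin with two lemmas on a general finite filtration, with $\tau(1)=1$. The first is the induction of \cite[Sections 4 and 5]{DLMV}.

\begin{lem}\label{lem:induction}
Let $J\subset\{1,\dots,n+1\}$ have at least two elements. For $a_j\in L^{p_j}$ put $b_{j,k}=\Delta_ka_j$ if $j\in J$, and $b_{j,k}=E_{k-1}a_j$ if $j\notin J$. Then
\[
\Big|\sum_k\tau(b_{1,k}\cdots b_{n+1,k})\Big|\lesssim\prod_{j=1}^{n+1}\|a_j\|_{p_j}.
\]
\end{lem}
\begin{proof}
For fixed signs $\epsilon_k$ we have $\sum_k\epsilon_ky_kz_k=\E(\sum_k\varepsilon_k\epsilon_ky_k)(\sum_k\varepsilon_kz_k)$. Hence
\begin{equation}\label{eq:radprod}
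\Big\|\sum_k\epsilon_ky_kz_k\Big\|_r\le\|(y_k)\|_{\Rad_{q_1}}\|(z_k)\|_{\Rad_{q_2}},\qquad\frac1r=\frac1{q_1}+\frac1{q_2}\le1.
\end{equation}
Let $i\in J$ and let $\{i,\dots,m\}$ be a proper subset of $\{1,\dots,n+1\}$. We claim that
\begin{equation}\label{eq:string}
\|(b_{i,k}\cdots b_{m,k})_k\|_{\Rad_{r_m}}\lesssim\prod_{j=i}^m\|a_j\|_{p_j},\qquad\frac1{r_m}=\sum_{j=i}^m\frac1{p_j}<1.
\end{equation}
For $m=i$ this is the first inequality in \eqref{eq:stein}. Let $m>i$, and assume the claim for the sequence $y_k=b_{i,k}\cdots b_{m-1,k}$. By \eqref{eq:radprod} and \eqref{eq:stein}, the sequence $(y_k\Delta_ka_m)$ obeys the required bound. Since $y_k\in L^{r_{m-1}}(\calN_k)$, Stein's and H\"older's inequalities also give
\[
\|(y_kE_ka_m)\|_{\Rad_{r_m}}=\|(E_k(y_ka_m))\|_{\Rad_{r_m}}\lesssim\|(y_k)\|_{\Rad_{r_{m-1}}}\|a_m\|_{p_m}.
\]
As $E_{k-1}=E_k-\Delta_k$, the claim follows for both possible forms of $b_{m,k}$.

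By cyclicity of the trace we may assume $1\in J$. Pick $i\in J$ with $i>1$. Apply \eqref{eq:radprod} with $r=1$ to $y_k=b_{1,k}\cdots b_{i-1,k}$ and $z_k=b_{i,k}\cdots b_{n+1,k}$, and then \eqref{eq:string} to both sequences.
\end{proof}

In the second lemma the coefficients need not commute with $\calN_k$.

\begin{lem}\label{lem:central}
If $c_k$ is a contraction in the centre of $\calN_{k-1}$ for each $k$, then $\|\sum_kc_k\Delta_ka\|_q\lesssim\|a\|_q$ for $1<q<\infty$.
\end{lem}
\begin{proof}
Let $y_k=\Delta_ka$ and $z_k=c_ky_k$. The $z_k$ are martingale differences with $\|z_k\|_q\le\|y_k\|_q$ and $z_k^*z_k\le y_k^*y_k$. By centrality,
\[
E_{k-1}(z_kz_k^*)=c_kE_{k-1}(y_ky_k^*)c_k^*\le E_{k-1}(y_ky_k^*).
\]
For $q\ge2$ the claim thus follows from \eqref{eq:burk}. Taking adjoints, the map $a\mapsto\sum_k(\Delta_ka)c_k$ is also bounded for $q\ge2$. This map is the transpose of the one in the statement under trace duality, which gives the case $q<2$.
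\end{proof}

\begin{thm}\label{thm:shift}
A Schur shift $S$ of complexity $l$ satisfies $\|S\|_{\vec p}\lesssim l$.
\end{thm}
\begin{proof}
By duality we have to estimate $\Lambda=\tau(T_S(a_1,\dots,a_n)a_{n+1})$. By density we may assume that the $a_j$ belong to $\calN$ and have supports of finite trace. The supremum $P$ of the left and right supports of all the $e_xa_je_y$ has finite trace and commutes with every $e_x$. Passing to $P\calN P$ and rescaling the trace, which is harmless since $\sum_j1/p_j=1$, we may assume $\tau(1)=1$.

With $S$ as in \eqref{eq:shift}, define
\[
e_Q=\sum_{x\in Q\cap\Omega}e_x,\qquad E_ka=\sum_{Q\in\calD_k}e_Qae_Q,\qquad\theta_{k,j}=\sum_{Q\in\calD_k}\sum_{x\in\Omega}\theta_{Q,j}(x)e_x.
\]
The $E_k$ are the conditional expectations onto an increasing sequence of algebras $\calN_k$, and $e_Q$ is central in $\calN_k$ for $Q\in\calD_k$. The three conditions on a shift say that the $\theta_{k,j}$ are contractions, that they are central in $\calN_{k-l}$, and that $\theta_{k,0}\cdots\theta_{k,n}=0$. We have
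\[
\Lambda=\sum_k\tau(\theta_{k,0}\,E_ka_1\,\theta_{k,1}\,E_ka_2\cdots\theta_{k,n}\,E_ka_{n+1}).
\]
Split this sum into the $l$ residue classes of $k$ modulo $l$. It suffices to bound each class independently of $l$. After relabelling the filtration along one class, $\theta_{k,j}$ is central in $\calN_{k-1}$.

Insert $E_k=E_{k-1}+\Delta_k$ in all $n+1$ places. Consider one of the $2^{n+1}$ resulting sums, and let $J$ be the set of places that carry $\Delta_k$. If $J=\varnothing$, the $\theta_{k,j}$ commute with all other factors, and the sum vanishes because their product is zero. If $J$ has one element, the sum vanishes because $\tau(y\Delta_ka)=0$ for $y\in\calN_{k-1}$.

If $\#J\ge2$, move each $\theta_{k,j}$ cyclically to the right, through the factors from $\calN_{k-1}$, until it meets a martingale difference. For $j\in J$ this turns $\Delta_ka_j$ into $c_{j,k}\Delta_ka_j$, where $c_{j,k}$ is a central contraction of $\calN_{k-1}$. We have $c_{j,k}\Delta_ka_j=\Delta_k\widetilde a_j$ with $\widetilde a_j=\sum_kc_{j,k}\Delta_ka_j$, and $\|\widetilde a_j\|_{p_j}\lesssim\|a_j\|_{p_j}$ by Lemma \ref{lem:central}. Lemma \ref{lem:induction} now gives the bound $\prod_j\|a_j\|_{p_j}$.
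\end{proof}

\section{Functions of commuting tuples}
Fix $n\ge1$ and put $\alpha=1/(4n+4)$. For a word $I=(i_1,\dots,i_m)$ in the letters $1,\dots,d$, write $|I|=m$ and $\partial_I=\partial_{i_1}\cdots\partial_{i_m}$. Let $M_I$, $1\le|I|\le n$, be symbols of the form \eqref{eq:fact} on $(\R^d)^{|I|+1}$. We call them a \emph{Taylor family} for a function $h$ if
\begin{equation}\label{eq:taylor}
h(A+U)=h(A)+\sum_{m=1}^n\sum_{|I|=m}T^A_{M_I}(U_{i_1},\dots,U_{i_m})+O(\|U\|^{n+1})
\end{equation}
in the operator norm as $U\to0$, whenever $A$ and $A+U$ are commuting tuples. This condition is linear in the pair $(h,(M_I))$. Taylor families are not unique when $d\ge2$, and our task is to find a locally factorizable one.

\subsection{A single scale}
Let $G_y(x)=\pi^{-d/2}y^{-d}e^{-|x|^2/y^2}$ for $y>0$.

\begin{lem}\label{lem:scale}
Let $h$ be a Schwartz function with $\widehat h$ compactly supported. Let $y>0$ and $\widehat F(\xi)=e^{y^2|\xi|^2/4}\,\widehat h(\xi)$, so that $h=F*G_y$. Then $h$ has a Taylor family $M_I^{h,y}$ with the following properties, where $m=|I|$ and $\kappa=y^{-m}\|F\|_\infty$.
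\begin{enumerate}
\item[(a)] $|\partial^\beta M_I^{h,y}|\lesssim_\beta\kappa y^{-|\beta|}$ for all $\beta$.
\item[(b)] $[M_I^{h,y}]_{c,\alpha}\lesssim\kappa\,(y/\delta(c))^{1/4}$ if $y\le\delta(c)$.
\item[(c)] For fixed $h$ and $x\in\R^d$, the value $M_I^{h,y}(x,\dots,x)$ is a polynomial in $1/y$ of degree at most $m$, with constant term $\partial_Ih(x)/m!$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Construction.} Choose Hermitian matrices $\gamma_1,\dots,\gamma_d$ that anticommute and have square $1$. Write $\gamma\cdot B=\sum_i\gamma_i\otimes B_i$, and let $\tr_0$ be the normalized trace in the matrix factor. Put $g(u)=\pi^{-d/2}e^{-u^2}$. A commuting tuple $B$ satisfies $(\gamma\cdot(B-z))^2=1\otimes|B-z|^2$, and therefore
\begin{equation}\label{eq:clifford}
h(B)=y^{-d}\int_{\R^d}F(z)\tr_0g\Big(\frac{\gamma\cdot(B-z)}y\Big)\ud z.
\end{equation}
Let $N=(n+1)d$. Cauchy's formula for $(i-u)^Ng(u)$ in the strip $|\operatorname{Im}u|\le1$ gives
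\[
g(u)=\int(i-u)^{-N}(w-u)^{-1}\ud\nu(w),\qquad u\in\R,
\]
where $\nu$ is a complex measure on $\{|\operatorname{Im}w|=1\}$ with finite absolute moments of all orders.

Use this in \eqref{eq:clifford} with $B=A+U$. Put $H=\gamma\cdot(A-z)/y$ and $W=\gamma\cdot U/y$, and expand each of the $N+1$ resolvents of $H+W$ in a Neumann series. The resolvents of $H$ have norm at most $1$. So the terms of degree above $n$ in $W$ add up to $O(\|W\|^{n+1})$, uniformly in $z$ and $w$. The part of degree $m$ is a finite sum of products
\[
\rho_0(H)W\rho_1(H)\cdots W\rho_m(H).
\]
Here $\rho_j(u)$ is a product of $a_j\ge1$ factors, each equal to $(i-u)^{-1}$ or $(w-u)^{-1}$, and $\sum_ja_j=N+1+m$. For $m\le n$ this forces $\max_ja_j\ge d+1$. Summing over these products, define
\begin{align*}
K_I(x_0,\dots,x_m)&=\sum\int\tr_0\big(\rho_0(\gamma\cdot x_0)\gamma_{i_1}\rho_1(\gamma\cdot x_1)\cdots\gamma_{i_m}\rho_m(\gamma\cdot x_m)\big)\ud\nu(w),\\
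M^{h,y}_I(x_0,\dots,x_m)&=y^{-m-d}\int_{\R^d}F(z)K_I\Big(\frac{x_0-z}y,\dots,\frac{x_m-z}y\Big)\ud z.
\end{align*}
Since $F\in L^1$, these symbols have the form \eqref{eq:fact} and satisfy \eqref{eq:taylor}.

\textbf{Proof of (a).} We may rescale to $y=1$. We have $\|(w-\gamma\cdot x)^{-1}\|\lesssim|w|/(1+|x|)$, and each derivative in $x$ produces one more resolvent. Writing out matrix entries, $M_I^{h,1}$ is a finite linear combination of $\nu$-integrals of functions
\begin{equation}\label{eq:conv}
\int_{\R^d}F(z)\prod_{j=0}^mr_j(x_j-z)\ud z,\qquad|\partial^\beta r_j(x)|\lesssim_\beta(1+|x|)^{-a_j-|\beta|}.
\end{equation}
The constants grow polynomially in $|w|$. This is absorbed by $\nu$, and we ignore it below. One of the $r_j$ is integrable together with its derivatives, so (a) follows.

\textbf{Proof of (b).} Again $y=1$. Let $\delta=\delta(c)\ge1$. Every $z$ has distance at least $\delta/4$ from one of the two separated balls of $W_c$. Splitting $F$ into two bounded pieces, we may assume that for one index $j$ we have $|x_j-z|\ge\delta/4$ whenever $x\in W_c$ and $F(z)\ne0$. We may then multiply $r_j$ by a smooth cutoff at scale $\delta$ that vanishes on $B(0,\delta/8)$. After taking out a factor $\delta^{-1/2}$, we are left with an expression \eqref{eq:conv} in which all $a_j\ge1/2$ and some $a_{j_0}\ge d+1/2$.

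A smooth piece of $r_j$ located where $1+|x|\sim2^k$, $k\ge0$, contributes $\lesssim2^{-k/2}$ to $\int|\widehat r_j(\eta)|(1+|\eta|)\ud\eta$. So this integral is $\lesssim1$. Up to a constant, \eqref{eq:conv} equals
\[
\int\Big[\int F(z)e^{-iz\cdot\sum_{j\ne j_0}\eta_j}r_{j_0}(x_{j_0}-z)\ud z\Big]\prod_{j\ne j_0}e^{i\eta_j\cdot x_j}\,\widehat r_j(\eta_j)\ud\eta_j.
\]
The bracket and its gradient in $x_{j_0}$ are $O(\|F\|_\infty)$. A function that is bounded by $1$ and $1$-Lipschitz is $\alpha$-H\"older at scale $\delta$ with constant $2\delta^\alpha$. Hence
\[
[M_I^{h,1}]_{c,\alpha}\lesssim\|F\|_\infty\,\delta^{-1/2}\,\delta^{(m+1)\alpha}\le\|F\|_\infty\,\delta^{-1/4}.
\]

\textbf{Proof of (c).} Let $v\in\R^d$, and let $U_1,\dots,U_d$ now be arbitrary small self-adjoint matrices. The same Neumann expansion shows that $K_I(v,\dots,v)$ is the coefficient of $U_{i_1}\cdots U_{i_m}$ in the power series of
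\[
\tr_0g(\gamma\cdot v+\gamma\cdot U)=G_1(v)\tr_0\exp\big(-2v\cdot U-(\gamma\cdot U)^2\big).
\]
The coefficients are unique, because matrices of all sizes are allowed. Consequently $M_I^{h,y}(x,\dots,x)$ is the coefficient of the same word in
\[
\int F(x-yv)G_1(v)\tr_0\exp\big(-2y^{-1}v\cdot U-y^{-2}(\gamma\cdot U)^2\big)\ud v,
\]
where we integrate coefficientwise. By Fourier inversion it suffices to evaluate this for $h(x)=e^{i\xi\cdot x}$ and $F=e^{y^2|\xi|^2/4}h$. Completing the square and shifting $v$ to $v-iy\xi/2$ turns the integral into
\[
e^{i\xi\cdot x}\int G_1(v)\tr_0\exp\big(i\xi\cdot U-2y^{-1}v\cdot U-y^{-2}(\gamma\cdot U)^2\big)\ud v.
\]
The coefficient of a word of length $m$ is a polynomial in $1/y$ of degree at most $m$. Its constant term is $e^{i\xi\cdot x}i^m\xi_{i_1}\cdots\xi_{i_m}/m!$, as claimed.
\end{proof}

\subsection{Summing the scales}
Let $\varphi\in C_c^\infty(\R^d)$ equal $1$ near the origin. For a Schwartz function $f$ define $\widehat f_k(\xi)=(\varphi(2^k\xi)-\varphi(2^{k+1}\xi))\widehat f(\xi)$ and $f^L=\sum_{|k|\le L}f_k$.

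\begin{prop}\label{prop:taylor}
The function $f^L$ has a Taylor family with $[M_I]_\alpha\lesssim\|\nabla^{|I|}f\|_\infty$, uniformly in $L$.
\end{prop}
\begin{proof}
The numbers $b_\sigma=(-1)^{\sigma-1}\binom{n+1}\sigma$ satisfy $\sum_{\sigma=1}^{n+1}b_\sigma P(\sigma)=P(0)$ for all polynomials $P$ of degree at most $n$. Put
\[
M_{I,k}=\sum_{\sigma=1}^{n+1}b_\sigma M_I^{f_k,\,2^k/\sigma},\qquad M_I=\sum_{|k|\le L}M_{I,k}.
\]
Since $\sum_\sigma b_\sigma=1$, the $M_I$ form a Taylor family for $f^L$.

Fix $I$, let $m=|I|$, and normalize $\|\nabla^mf\|_\infty=1$. By Lemma \ref{lem:scale}(c), $M_{I,k}(x,\dots,x)=\partial_If_k(x)/m!$. A sum of the $\partial_If_k$ over an interval of indices is the convolution of $\partial_If$ with a kernel of $L^1$ norm $\lesssim1$. So any such sum of the $M_{I,k}$, and in particular $M_I$, is $O(1)$ on the diagonal.

The spectrum of $f_k$ lies where $|\xi|\sim2^{-k}$. Hence, for $h=f_k$ and $y=2^k/\sigma$, we have $\|F\|_\infty\lesssim\|f_k\|_\infty\lesssim2^{km}$, that is, $\kappa\lesssim1$. Fix $c$ and let $\delta=\delta(c)$. By Lemma \ref{lem:scale}(b), the terms with $2^k\le\delta$ contribute $O(1)$ to $[M_I]_{c,\alpha}$. Let $M'$ be the sum of the remaining terms. Lemma \ref{lem:scale}(a) gives $|\partial^\beta M'|\lesssim_\beta\delta^{-|\beta|}$ everywhere for $|\beta|\ge1$. Since also $|M'(c_0,\dots,c_0)|\lesssim1$, we get $|M'|\lesssim1$ on $\prod_jB(c_j,\delta/3)$. Example \ref{ex:smooth} yields $[M']_{c,\alpha}\lesssim1$.
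\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tuples}]
We have $f(A)=(2\pi)^{-d}\int\widehat f(\xi)e^{i\xi\cdot A}\ud\xi$. For a $C^n$ path $H(t)$ of self-adjoint operators, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\frac1{n!}\frac{\mathrm d^n}{\mathrm dt^n}e^{iH}=\sum_{m=1}^n\sum_{\substack{n_1+\dots+n_m=n\\n_j\ge1}}i^m\int_{\Sigma_m}e^{is_0H}\frac{H^{(n_1)}}{n_1!}e^{is_1H}\cdots\frac{H^{(n_m)}}{n_m!}e^{is_mH}\ud s.
\end{equation}
Here $\Sigma_m=\{s_j\ge0,\ s_0+\dots+s_m=1\}$ and $\mathrm ds=\mathrm ds_1\cdots\mathrm ds_m$. It follows that $f(A(t))$ is of class $C^n$ in the operator norm, and that its $n$th derivative has $L^p$ norm at most $C_A\int|\widehat f(\xi)|(1+|\xi|)^n\ud\xi$. For $f-f^L$ this integral tends to zero, so it suffices to estimate the derivative of $f^L(A(t))$.

Insert $U=A(t+\epsilon)-A(t)$ in \eqref{eq:taylor}, with the family of Proposition \ref{prop:taylor}, and compare the coefficients of $\epsilon^n$. This gives
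\[
\frac1{n!}\frac{\mathrm d^n}{\mathrm dt^n}f^L(A(t))=\sum_{m=1}^n\sum_{|I|=m}\ \sum_{\substack{n_1+\dots+n_m=n\\n_j\ge1}}T^{A(t)}_{M_I}\Big(\frac{A_{i_1}^{(n_1)}(t)}{n_1!},\dots,\frac{A_{i_m}^{(n_m)}(t)}{n_m!}\Big).
\]
Lemma \ref{lem:limit}(a) and Theorem \ref{thm:main}, with the exponents $np/n_j$, prove the estimate.

Suppose now that $A(t)-A(0)$ is of class $C^n$ in $L^p$, and restrict $t$ to a compact interval. For Schwartz functions the last assertion follows from \eqref{eq:duhamel}. A general $f\in C^n$ may be assumed compactly supported, and is then a limit of test functions in the $C^n$ norm. The derivatives of $A$ are bounded in every $L^q$ with $q\ge p$. By the estimate just proved, the derivatives of orders $1,\dots,n$ of the approximating operator functions converge uniformly in $L^p$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kop}]
We argue as in \cite{PSS}. Let $R(f)$ be the Taylor remainder in the statement. By \eqref{eq:duhamel},
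\[
R(f)=\int_0^1\frac{(1-t)^{n-1}}{(n-1)!}\frac{\mathrm d^n}{\mathrm dt^n}f(A+tV)\ud t
\]
with convergence in $L^1(\calN)$. Let $H=\xi\cdot(A+tV)$ and $W=\xi\cdot V$. Taking the trace in \eqref{eq:duhamel} and merging the two outer exponentials, we get
\[
\tau\Big(\frac{\mathrm d^n}{\mathrm dt^n}e^{iH}\Big)=n!\,i^n\int_{\Sigma_{n-1}}s_0\,\tau\big(e^{is_0H}W\cdots e^{is_{n-1}H}W\big)\ud s.
\]
By cyclic symmetry the weight $s_0$ may be replaced by $1/n$. Integrating against $\widehat f$ yields
\[
\tau\Big(\frac{\mathrm d^n}{\mathrm dt^n}f(A+tV)\Big)=\sum_{j=1}^d\tau\Big(V_j\frac{\mathrm d^{n-1}}{\mathrm dt^{n-1}}(\partial_jf)(A+tV)\Big).
\]
Theorem \ref{thm:tuples}, with order $n-1$ and $p=n/(n-1)$, now gives $|\tau(R(f))|\lesssim\|\nabla^nf\|_\infty\|V\|_n^n$. So $(\partial^\beta f)_{|\beta|=n}\mapsto\tau(R(f))$ is a bounded functional on a subspace of a finite product of copies of $C_0(\R^d)$. The Hahn--Banach and Riesz representation theorems provide the measures.
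\end{proof}

\section{Optimality of the regularity}\label{sec:sharp}
\begin{prop}
Let $0\le s\le d/2$, and exclude the case $n=1$, $p=2$. Then $\|M\|_{\vec p}$ is unbounded on the set of smooth symbols with $\|M\|_{\HM_s}\le2$.
\end{prop}
\begin{proof}
There is $m\in\{1,\dots,n\}$ with $p_m\ne2$. The matrix units are not unconditional in $S^{p_m}$, so there are finite sign matrices $\epsilon$ whose norm as Schur multipliers on $S^{p_m}$ is arbitrarily large. Take disjoint finite sets $\Omega_0,\dots,\Omega_n\subset\R^d$ such that $\Omega_{m-1}$ and $\Omega_m$ index the rows and columns of $\epsilon$, while the others are single points. Let
\[
M(x)=\sum_{c\in\Omega_0\times\dots\times\Omega_n}\epsilon(c_{m-1},c_m)\prod_{j=0}^n\phi(x_j-c_j),\qquad\phi=\frac1L\sum_{l=L}^{2L-1}\chi(2^l\,\cdot),
\]
where $\chi$ is a test function with $0\le\chi\le1=\chi(0)$. By almost orthogonality, $\|\phi\|_{H^{d/2}}\lesssim L^{-1/2}$. For large $L$ the summands of $M$ have disjoint supports, which stay in a fixed compact set away from the diagonal. Thus $\|M\|_{\HM_s}\le2$ for large $L$.

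Choose the $e_x$, $x\in\bigcup_j\Omega_j$, of infinite rank on a separable Hilbert space. Let $P_j=\sum_{x\in\Omega_j}e_x$ and $P_{n+1}=P_0$. By polar decomposition, every $b\in P_mS^{p_m'}P_{m-1}$ is a product $a_{m+1}\cdots a_{n+1}a_1\cdots a_{m-1}$ with $a_j\in P_{j-1}S^{p_j}P_j$ and $\prod_{j\ne m}\|a_j\|_{p_j}=\|b\|_{p_m'}$. Testing $\tr(T_M(a_1,\dots,a_n)a_{n+1})$ on these operators shows that $\|M\|_{\vec p}$ is at least the multiplier norm of $\epsilon$.
\end{proof}

\appendix
\section{Multilinear Fourier multipliers on Lie groups}
We deduce Corollary \ref{cor:Lie} from Theorem \ref{thm:HM}. The argument adapts the linear transference of \cite{CS,PRS,PST}.

Let $W$ be a small relatively compact open neighbourhood of the identity inside the exponential chart. Write $J(f)=1_W\lambda(f)1_W$; this operator has kernel $f(xy^{-1})$ on $W\times W$. The map $a\mapsto1_Wa1_W$ is contractive in the operator norm. It has norm at most $|W|$ from $L^1(\widehat G)$ to $S^1$, as one sees by factorizing $a$ and using $\|1_W\lambda(h)\|_{S^2}=|W|^{1/2}\|h\|_2$. Interpolation gives
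\begin{equation}\label{eq:J}
\|J(f)\|_{S^q}\le|W|^{1/q}\|\lambda(f)\|_{L^q(\widehat G)},\qquad1\le q\le\infty.
\end{equation}
Fix a non-zero $u\ge0$ in $C_c^\infty(W)$ and put $\phi(g)=\int u(gy)u(y)\ud y$. Choose a compact neighbourhood $U$ of the identity so small that the set $K$ of products of $n$ elements of $U$ satisfies $K\supp u\subset W$ and $\phi>0$ on $K$. Let $\psi\in C_c^\infty(G)$ satisfy $\psi(g^{-1})\phi(g)=1$ for $g\in K$.

The operator to be estimated is $\lambda(F)$ for a bounded function $F$ supported in $K$. Let $\chi$ be a test function that equals $1$ on $W$ and is supported near $\overline W$, and set
\[
M(x)=m(x_0x_1^{-1},\dots,x_{n-1}x_n^{-1})\prod_{j=0}^n\chi(x_j).
\]
In the chart, the vector $(\log(x_{j-1}x_j^{-1}))_{j=1}^n$ depends smoothly on $x$ and has length comparable to $\delta(x)$. So $M$ satisfies \eqref{eq:mikhlin} up to a constant. If $x_n\in\supp u$ and $m(x_0x_1^{-1},\dots,x_{n-1}x_n^{-1})\ne0$, then all the $x_j$ lie in $W$. Comparing kernels, we find $u\lambda(F)u=uTu$, where $T$ is the operator of Lemma \ref{lem:limit}(b) for the Haar measure on $W$ and $a_j=J(f_j)$. By Theorem \ref{thm:HM} and \eqref{eq:J},
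\[
\|u\lambda(F)u\|_{S^p}\lesssim\prod_{j=1}^n\|\lambda(f_j)\|_{L^{p_j}(\widehat G)}.
\]
Finally, for $h\in C_c^\infty(G)$ we have
\[
\tau(\lambda(F)\lambda(h))=\int_GF(g)\phi(g)(\psi h)(g^{-1})\ud g=\tr\big(u\lambda(F)u\,J(\psi h)\big).
\]
The function $\psi$ lies in the Fourier algebra of $G$, so it is a bounded Fourier multiplier on $L^{p'}(\widehat G)$. By \eqref{eq:J}, $\|J(\psi h)\|_{S^{p'}}\lesssim\|\lambda(h)\|_{L^{p'}(\widehat G)}$. Corollary \ref{cor:Lie} follows by duality. \qed

\end{document}
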